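\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{A subdiffusive rate of convergence in first-passage percolation\\ under minimal moments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study first-passage percolation on $\Z^d$, $d\ge2$, with i.i.d.\ nonnegative weights whose atom at zero is subcritical. The best known bound on the gap between the mean passage time $\E T(0,x)$ and the time constant $\mu(x)$ has order $(\|x\|_1\log\|x\|_1)^{1/2}$, and the best known bound on the variance has order $\|x\|_1/\log\|x\|_1$. We prove that $T(0,x)-\mu(x)$ has order at most $\|x\|_1^\chi$, where $\chi<1/2$ depends only on $d$. Nothing is assumed about the limit shape, and the moment conditions are the weakest possible. This answers a question of Kesten and gives the rate $t^{\chi-1}$ in the shape theorem.
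\end{abstract}

\section{Introduction}

\subsection{The model}
Fix $d\ge2$ and attach i.i.d.\ weights $t_e\in[0,\infty)$ to the nearest-neighbor edges of $\Z^d$. The passage time of a path $\gamma$ is $T(\gamma)=\sum_{e\in\gamma}t_e$, and $T(x,y)$ is the infimum of $T(\gamma)$ over paths from $x$ to $y$. A self-avoiding path attaining the infimum is a geodesic. Our only standing assumption is
\begin{itemize}
\item[\bf (A)] $\Pp(t_e=0)<p_c$, the critical probability of bond percolation on $\Z^d$.
\end{itemize}
Under (A) there is a norm $\mu$ on $\R^d$, the time constant, such that $T(0,nx)/n\to\mu(x)$ in probability for each $x\in\Z^d$ \cite{CD,Kes86}. Put
\[
B_0=\{x\in\R^d:\mu(x)\le1\},\qquad B(t)=\{x\in\Z^d:T(0,x)\le t\}+[-\tfrac12,\tfrac12]^d .
\]
Let $Z$ be the minimum of $2d$ independent copies of $t_e$. The shape theorem \cite{CD,Kes86} says that if $\E Z^d<\infty$, then almost surely, for each $\epsilon>0$, one has $(1-\epsilon)B_0\subset B(t)/t\subset(1+\epsilon)B_0$ for all large $t$.

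\subsection{Main results}
The first theorem bounds the random and the nonrandom fluctuations together. The second gives outer and inner rates in the shape theorem.

\begin{theorem}\label{thm:fluct}
There is $\chi=\chi(d)<1/2$ such that the following hold under (A).
\begin{itemize}
\item[(a)] $\Pp(|T(0,x)-\mu(x)|>\|x\|_1^\chi)\to0$ as $\|x\|_1\to\infty$.
\item[(b)] If $p>0$ and $\E Z^p<\infty$, there is $C$ such that $\E|T(0,x)-\mu(x)|^p\le C\|x\|_1^{p\chi}$ for all $x\in\Z^d$. In particular,
\begin{align*}
\mu(x)\le\E T(0,x)&\le\mu(x)+C\|x\|_1^\chi&&\text{if }\E Z<\infty,\\
\Var T(0,x)&\le C\|x\|_1^{2\chi}&&\text{if }\E Z^2<\infty .
\end{align*}
\end{itemize}
\end{theorem}

The condition in (b) is necessary, since for $x\ne0$ the time $T(0,x)$ is at least the smallest weight at the origin.

\begin{theorem}\label{thm:shape}
Assume (A), and let $\chi$ be as above. There is $C$ such that almost surely
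\begin{equation}\label{eq:outer}
B(t)/t\subset(1+Ct^{\chi-1})B_0\quad\text{for all large }t .
\end{equation}
Let $\gamma\in[\chi,1)$. If $\E Z^{d/\gamma}<\infty$, there is $C$ such that almost surely
\begin{equation}\label{eq:inner}
(1-Ct^{\gamma-1})B_0\subset B(t)/t\quad\text{for all large }t .
\end{equation}
If $\E Z^{d/\gamma}=\infty$, then almost surely \eqref{eq:inner} fails for every $C$.
\end{theorem}

Since $\E t_e^\beta<\infty$ implies $\E Z^{2d\beta}<\infty$, any moment of order $\beta>1$ gives both inclusions with a rate $t^{-1/2-\epsilon}$. Both theorems are proved in Section~\ref{sec:shape}.

\subsection{Relation to previous works}
Kesten \cite{Kes93} proved that $\Var T(0,x)\le C\|x\|_1$, and asked in his Remark~1 for a bound $\|x\|_1^{1-\epsilon}$. Benjamini, Kalai and Schramm \cite{BKS} gained a factor $\log\|x\|_1$ for two-valued weights. Their bound was extended by Bena\"im and Rossignol \cite{BR} and by Damron, Hanson and Sosoe \cite{DHS1,DHS}, and it has remained the best unconditional one on $\Z^d$.

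For the mean, Alexander \cite{Ale97} obtained $\E T(0,x)-\mu(x)\le C\|x\|_1^{1/2}\log\|x\|_1$ under an exponential moment. Following work of Zhang \cite{Zha} on low moments, Damron and Kubota \cite{DK} improved this to $C(\|x\|_1\log\|x\|_1)^{1/2}$ when the minimum of $d$ weights has two moments, a condition which implies $\E Z^4<\infty$. Under the same condition they proved an outer rate $(\log t/t)^{1/2}$. They also proved an inner rate $t^{-1/2}(\log t)^4$ when $\E t_e^\beta<\infty$ for some $\beta>1+1/d$. Tessera \cite{Tes} obtained $(\log t/t)^{1/2}$ on both sides under an exponential moment. For directed polymers, Alexander and Zygouras \cite{AZ} went below the square root by a logarithmic factor. Theorems~\ref{thm:fluct} and~\ref{thm:shape} improve each of the first-passage bounds above by a power, under weaker hypotheses.

Power savings were recently found for rotationally invariant continuum models, by Basu, Sidoravicius and Sly \cite{BSS} in the plane and by Armstrong and Bou-Rabee \cite{AB} in all dimensions. The latter paper records Kesten's question as open on the lattice. It announces a companion result for lattice directions in which $\mu$ satisfies a nondegenerate $C^{2,\alpha}$ condition, and notes that this condition is not known for any distribution.

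Our overall scheme is that of these two papers: a small gain over the Efron--Stein bound at one scale is converted into a power. As in \cite{AB}, we control an exponential moment of $T-\mu$, chain over endpoints, compare with independent slabs, and use the averaging idea of \cite{BKS}. Two further ingredients remove the need for curvature.
\begin{itemize}
\item We work in coordinates fitted to a thin cap of $B_0$. In them every limit shape, including one with corners or flat faces, satisfies the same estimates (Section~\ref{sec:comparison}).
\item We obtain the variance gain without hypercontractivity. We bound only the first-order terms of the Hoeffding decomposition, but do so at many scales (Section~\ref{sec:directed}). This reduction is in the spirit of Tsirelson's theory of noises \cite{Tsi} and of the spectral sample in \cite{GPS}.
\end{itemize}
The treatment of the mean follows Alexander \cite{Ale97}, and heavy tails are handled with the shells of \cite{CD,Kes86} and an estimate of Ahlberg \cite{Ahl}.

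\begin{remark}
We do not find the optimal exponent, which is predicted to be $1/3$ when $d=2$. The value of $1/2-\chi$ given by the proof is extremely small.
\end{remark}

\section{Concentration inequality}\label{sec:conc}

We begin with bounded weights and keep track of the bound. Throughout this section we assume, for some $K\ge2$, that $0\le t_e\le K$ and that for all $k\ge1$
\begin{equation}\label{eq:K}
\Pp\bigl(\exists\text{ self-avoiding }\gamma\text{ from }0\text{ with at least }k\text{ edges and }T(\gamma)<k/K\bigr)\le Ke^{-k/K}.
\end{equation}
Under (A), Kesten \cite[Proposition~5.8]{Kes86} proved such an estimate for the weights $t_e\wedge1$, with some positive constants. Hence the weights $t_e\wedge K$ satisfy \eqref{eq:K} for all large $K$. By \eqref{eq:K}, geodesics exist and $\|x\|_1/K\le\mu(x)\le K\|x\|_1$.

Write $\|Y\|_\psi=\inf\{s>0:\E e^{|Y|/s}\le2\}$. This is a norm which dominates $\E|Y|$, and $\Pp(|Y|>\lambda\|Y\|_\psi)\le2e^{-\lambda}$. Conversely, an exponential tail bound controls the norm. A maximum of $k$ variables has norm at most $C\log(k+1)$ times the largest of their norms.

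\begin{theorem}\label{thm:bounded}
There are $\alpha<1/2$ and $C$, depending only on $d$, such that
\[
\|T(0,x)-\mu(x)\|_\psi\le CK^C\|x\|_1^\alpha\quad\text{for all }x\in\Z^d .
\]
\end{theorem}

The proof is completed in Section~\ref{sec:proof}. In this section $C$ and $c$ denote positive constants that depend only on $d$ and may change from line to line.

\subsection{Properties of passage times}
For $u,v\in\R^d$ put $T(u,v)=T(\lfloor u\rfloor,\lfloor v\rfloor)$, rounding each coordinate, and let $h(v)=\E T(0,v)$. Then $h\ge\mu$ on $\Z^d$. Call a linear functional $\ell$ \emph{supporting} if $\max_{B_0}\ell=1$. Given such an $\ell$, fix $u_0$ with $\mu(u_0)=\ell(u_0)=1$ and define
\[
g=\mu-\ell,\qquad \tau(u,v)=T(u,v)-\ell(v-u).
\]
The function $g$ is nonnegative, subadditive and positively homogeneous, and $\ell\ge-g/2$. The reduced time $\tau$ obeys the triangle inequality and is additive along geodesics. Also $\tau(u,v)-g(v-u)=T(u,v)-\mu(v-u)$.

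The first lemma is a form of the van den Berg--Kesten inequality; compare \cite[Theorem~4.8]{Kes86}.

\begin{lemma}\label{lem:BK}
Let $\mathcal F$ be a countable family of $k$-tuples $(\gamma_i)$ of pairwise edge-disjoint self-avoiding paths. Let $T_1,\dots,T_k$ be passage times in independent copies of the weights. For all $y$,
\[
\Pp\Bigl(\exists(\gamma_i)\in\mathcal F:\sum_iT(\gamma_i)\le y\Bigr)\le\Pp\Bigl(\exists(\gamma_i)\in\mathcal F:\sum_iT_i(\gamma_i)\le y\Bigr).
\]
\end{lemma}
\begin{proof}
We may take $\mathcal F$ finite. One edge at a time, replace $t_e$ by independent copies $t_e^{(i)}$, with $\gamma_i$ using the $i$th copy. Each tuple uses $e$ at most once. So, given all other variables, the event has the form $\bigcup_i\{t_e\le y_i\}$ with $y_i\in[-\infty,\infty]$. It becomes $\bigcup_i\{t_e^{(i)}\le y_i\}$, whose probability is at least as large.
\end{proof}

The next two lemmas are versions of arguments in \cite{Ale97,Tes}.

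\begin{lemma}\label{lem:hull}
Let $r>0$ and $0<\epsilon\le1/2$. Suppose that for every supporting $\ell$ there is $z\in\Z^d$ with $0<\mu(z)\le r$ and $\ell(z)\ge(1-\epsilon)h(z)$. Then for all $x\in\Z^d$,
\[
h(x)-\mu(x)\le2\epsilon\mu(x)+(d+1)\sup_{\mu(y)\le r}\bigl(h(y)-\mu(y)\bigr)+CK .
\]
\end{lemma}
\begin{proof}
Comparing support functions shows that the convex hull of the points $z/h(z)$, for $z\in\Z^d$ with $0<\mu(z)\le r$, contains $(1-\epsilon)B_0$. By Carath\'eodory's theorem, $x=\sum_{j=0}^d\beta_jz_j$ for some such $z_j$, with $\beta_j\ge0$ and $\sum\beta_jh(z_j)\le(1+2\epsilon)\mu(x)$. Put $y_j=(\beta_j-\lfloor\beta_j\rfloor)z_j$. Subadditivity gives $h(x)\le\sum\lfloor\beta_j\rfloor h(z_j)+\sum h(y_j)+CK$. Now use $\mu(y_j)\le(\beta_j-\lfloor\beta_j\rfloor)h(z_j)$.
\end{proof}

\begin{lemma}\label{lem:apriori}
For nonzero $x\in\Z^d$ and $y\ge0$,
\begin{align}
\Pp(|T(0,x)-h(x)|\ge y)&\le C\exp\bigl(-cy^2/(K^5\mu(x))\bigr),\label{eq:gauss}\\
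\|T(0,x)-\mu(x)\|_\psi&\le CK^C(1+\mu(x))^{3/4}.\label{eq:apriori}
\end{align}
\end{lemma}
\begin{proof}
We have $T(0,x)\le K\|x\|_1$. So by \eqref{eq:K}, outside an event of probability $e^{-\|x\|_1}$, all geodesics from $0$ to $x$ have at most $k=2K^2\|x\|_1$ edges. Talagrand's inequality \cite[Theorem~8.1.1]{Tal} says that a minimum of sums, each of at most $k$ out of a finite family of independent $[0,K]$-valued variables, deviates from its median by $y$ with probability at most $4\exp(-y^2/(4K^2k))$. Only $y\le K\|x\|_1$ matters, and \eqref{eq:gauss} follows.

Fix a supporting $\ell$ and $r\ge K$. Put $\beta=K^{-3}r^{-1/2}$ and $\Psi=\sum_z\E e^{-\beta\tau(0,z)}$, summed over $z\in\Z^d$ with $r\le\mu(z)\le2r$. Cut a geodesic from $0$ to $v\in\Z^d$ each time it first reaches $\mu$-distance $r$ from the previous cut. The leftover piece has reduced time at least $-r$. Summing over the cut points and using Lemma~\ref{lem:BK} gives
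\[
\E e^{-\beta\tau(0,v)}\le e^{\beta r}\sum_{k\ge\mu(v)/(2r)-1}\Psi^k .
\]
For $v=\lfloor ju_0\rfloor$ the left side is at least $e^{-o(j)}$, by Jensen's inequality. Hence $\Psi\ge1$. The sum defining $\Psi$ has at most $C(Kr)^d$ terms, and by \eqref{eq:gauss} each is at most $Ce^{-\beta(h(z)-\ell(z))}$. So some $z$ satisfies $h(z)-\ell(z)\le CK^3r^{1/2}\log(Kr)$.

If $\mu(x)\ge CK^C$, apply Lemma~\ref{lem:hull} with radius $2r$, where $r=\mu(x)^{2/3}$, bounding the supremum there by $CK^2r$. This gives $h(x)-\mu(x)\le CK^3\mu(x)^{2/3}\log(K\mu(x))$, and \eqref{eq:apriori} follows from \eqref{eq:gauss}. For smaller $\mu(x)$, \eqref{eq:apriori} is trivial.
\end{proof}

\subsection{A variance bound for directed models}\label{sec:directed}
This subsection does not refer to the lattice model. Let $J$ be a large integer and put
\[
r=2^J,\qquad M=r^{10},\qquad L=M^{J+1},\qquad\Lambda=(\log L)^3 .
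\]
Then $\Lambda\le CJ^6$, so every fixed power of $\Lambda$ is $o(r)$.

Let $\LL$ be an abelian group, $\xi:\LL\to\R$ an additive map, $\cA\subset\LL$ a finite set, and $\theta:\cA\to[0,\infty)$ a function. Let $X_i=(X_i(a,b))_{a,b\in\LL}$, $i\ge1$, be i.i.d.\ arrays, called \emph{rows}, with $X_i(a,b)=\infty$ unless $b-a\in\cA$. We assume that the translate $X_i(\cdot-v,\cdot-v)$ has the law of $X_i$ for all $v\in\LL$. A \emph{route} is a sequence $(a_i)$ with increments in $\cA$, and its cost in row $i$ is $X_i(a_{i-1},a_i)$. Let $G_t(b)$ be the least total cost in rows $1,\dots,t$ of a route with $a_0=0$ and $a_t=b$. Call a point \emph{reachable} if it is a sum of at most $3L$ elements of $\cA$. For a constant $C_0$, we assume the following.
\begin{itemize}
\item[\bf (D0)] At most $L^{C_0}$ points are reachable, and $\theta,|\xi|\le L^{C_0}$ on $\cA$.
\item[\bf (D1)] $|X_i(a,b)-\theta(b-a)|\le\Lambda$ whenever $b-a\in\cA$.
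\item[\bf (D2)] $X_i$ is a function of a countable family $\omega_i=(\omega_{i,e})_e$ of independent variables, and the $\omega_i$ are i.i.d. Each index $e$ has a position $\xi(e)\in\R$, and $X_i(a,b)$ depends only on the $\omega_{i,e}$ with $|\xi(e)-\xi(a)|\le\Lambda(1+\theta(b-a))$.
\item[\bf (D3)] For each $m\in\{1,M,\dots,M^{J+1}\}$ there is $w_m\in\LL$ with $\Delta_m:=|\xi(w_m)|\ge\sqrt m/2$ such that, with probability at least $1-e^{-(\log L)^2}$,
\begin{gather*}
G_m(0)\le\Lambda\sqrt m,\qquad G_m(w_m)\le\Lambda\sqrt m,\\
|\xi(b)|\le2\Delta_m\bigl(G_j(b)/\sqrt m+\Lambda\bigr)\quad\text{for all }j\le m,\ b\in\LL .
\end{gather*}
\end{itemize}
Informally, (D3) says that $\Delta_m$ is the distance a route can move sideways in $m$ rows at a cost of about $\sqrt m$. No growth law for $\Delta_m$ is assumed.

\begin{theorem}\label{thm:directed}
Let $\delta>0$, and let $J$ be large enough in terms of $\delta$ and $C_0$. If $\E G_L(b)\le\Lambda\sqrt L$, there are $t\in[L,2L]$ and $b'\in\LL$ such that $G_t(b')$ is finite and
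\[
\Pp\bigl(G_L(b)\le\E G_t(b')-\delta\sqrt L\bigr)\le\delta .
\]
\end{theorem}

\begin{proof}
We write $\varepsilon_L$ for a quantity that decays faster than every power of $L$, and ``w.h.p.'' for ``with probability $1-\varepsilon_L$''. Whether a cost is finite is not random, and all finite costs below are bounded by a fixed power of $L$. So discarding an event of probability $\varepsilon_L$ changes the expectations below by $\varepsilon_L$. By stationarity and a union bound, w.h.p.\ the bounds of (D3) hold from all reachable starting points and all starting rows up to $3L$. In particular, w.h.p.\ every stretch of at most $m$ rows of every route costs at least $-\Lambda\sqrt m$.

\medskip\noindent\emph{Step 1: choice of the endpoint.}
Let $f(t,b')=\E G_t(b')$. For $m\in\{1,M,\dots,M^{J-1}\}$ put $V_m=(2r^3m,\,r^3w_m)$. Choose integers $j_m\ge0$ minimizing
\[
f\Bigl((L,b)+\sum_mj_mV_m\Bigr)+\Pi,\qquad\text{where }\Pi=r^4\sum_mj_m\sqrt m,
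\]
subject to the time coordinate being at most $3L$. Let $(t,b')$ be the resulting point, and set $F=G_t(b')$.

Comparison with $j_m\equiv0$ gives $\E F+\Pi\le\Lambda\sqrt L$. By (D3) with $m=L$ we have $\E F\ge-4\Lambda\sqrt L$. So $\Pi\le5\Lambda\sqrt L$, and $t-L\le2\Pi M^{(J-1)/2}/r\le L$. Hence $(t,b')+V_m$ was also a competitor, and
\begin{equation}\label{eq:nodrop}
f((t,b')+V_m)\ge\E F-r^4\sqrt m .
\end{equation}
By (D3), w.h.p.\ each displacement $V_m$ can be made at cost at most $2r^3\Lambda\sqrt m$. Thus w.h.p.\ $F\le G_L(b)+10\Lambda^2\sqrt L/r$. By Chebyshev's inequality it now suffices to prove
\begin{equation}\label{eq:var}
\Var F\le C\Lambda^6L/r .
\end{equation}

\noindent\emph{Step 2: a recursion over scales.}
Let $F=\sum_{S\subset\{1,\dots,t\}}F_S$ be the orthogonal (Hoeffding) decomposition of $F$ with respect to $\omega_1,\dots,\omega_t$. For $0\le k\le J$, cut $\{1,\dots,t\}$ into consecutive \emph{$k$-blocks} of length $M^k$, the last one possibly shorter. Let $N_k(S)$ be the number of $k$-blocks meeting $S$, and put $D_k=\sum_SN_k(S)\,\E F_S^2$. Then $\Var F\le D_J$. By (D1), changing one row changes $F$ by at most $2\Lambda$, so $D_0\le2\Lambda^2L$.

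Let $Q$ be a $(k+1)$-block and let $\cO$ be generated by the $\omega_i$ with $i\notin Q$. For a $k$-block $I\subset Q$, write $\omega_I=(\omega_i)_{i\in I}$ and
\[
f_I=\E[F\mid\cO,\omega_I]-\E[F\mid\cO]=\sum_{S:\ \emptyset\ne S\cap Q\subset I}F_S .
\]
Put $E_k=\sum_Q\sum_{I\subset Q}\E f_I^2$. A $(k+1)$-block that meets $S$ contains either exactly one or at least two $k$-blocks that meet $S$. Therefore $2D_{k+1}\le D_k+E_k$, and
\[
\Var F\le2^{-J}D_0+\max_{k<J}E_k .
\]
Since $2^J=r$, it remains to show that $E_k\le C\Lambda^6L/r$.

Fix $k<J$ and write $m=M^k$, $w=w_m$, $\Delta=\Delta_m$. Changing the sign of $\xi$ if necessary, assume $\xi(w)=\Delta$. A short last block $Q$ contributes at most $\E\Var(F\mid\cO)\le\Lambda^2Mm\le\Lambda^2L/M$. From now on $Q$ has full length.

\medskip\noindent\emph{Step 3: averaging over translates of $Q$.}
For $j\in\{1,\dots,r\}$ form a new sequence of rows by listing, in order,
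\begin{itemize}
\item the rows before $Q$, followed by $r^3m$ fresh independent rows;
\item the rows of $Q$ translated by $jr^2w$, followed by $r^3m$ more fresh rows;
\item the rows after $Q$, translated by $r^3w$.
\end{itemize}
The new rows are i.i.d.\ with the original law. Their conditional law given $\cO$ does not depend on $j$. Let $F_j$ be the least cost of a route through them from $0$ to $b'+r^3w$, so that $\E F_j=f((t,b')+V_m)$.

An optimal route for $F$ yields a route for $F_j$. Translate its pieces along with the rows, and cross the $2r^3$ fresh blocks of length $m$ with displacements $0$ or $w$. By (D3), w.h.p.\ $F_j\le F+2r^3\Lambda\sqrt m$. Together with \eqref{eq:nodrop}, this gives
\begin{equation}\label{eq:close}
\E|F-F_j|=\E(F-F_j)+2\E(F_j-F)_+\le2r^4\sqrt m,\qquad \E F_j\le2\Lambda\sqrt L .
\end{equation}

Let $\mathbf j$ be uniform on $\{1,\dots,r\}$ and independent of everything else. Put $F'=F_{\mathbf j}$, and define $f_I'$ from $F'$ as $f_I$ was defined from $F$. Let $\Phi=\sum_{I\subset Q}f_I$. Given $\cO$, this variable is centered, and it changes by at most $2\Lambda$ when one row of $Q$ is changed. By the bounded differences inequality, w.h.p.\ $|\Phi|\le\Lambda^2\sqrt{Mm}$. Moreover
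\[
\sum_{I\subset Q}\E f_I^2=\E[F\Phi]=\E[(F-F')\Phi]+\sum_{I\subset Q}\E[f_I'f_I].
\]
Using $2f_I'f_I\le f_I'^2+f_I^2$, \eqref{eq:close} and $r^4\sqrt M=M/r$, we obtain
\begin{equation}\label{eq:replace}
\sum_{I\subset Q}\E f_I^2\le\frac{C\Lambda^2Mm}r+\sum_{I\subset Q}\E f_I'^2 .
\end{equation}

\noindent\emph{Step 4: one block cannot predict the position of the route.}
Split $Q$ into groups $P$ of $r$ consecutive $k$-blocks. For $u\in\Z$, call $[ur^2\Delta,(u+1)r^2\Delta)$ \emph{strip $u$}. Choose an optimal route for $F'$ by a fixed rule applied to the new sequence of rows. For each step $(a,a')$ that it takes in a translated row of $P$, mark the interval with center $\xi(a)$ and radius $\Lambda(1+\theta(a'-a))$. Let $Y_P$ be the diameter of the union of these intervals, and let $U'$ be the set of strips that meet the union. Put $U=U'-\mathbf j$. Then
\[
|U|\le2+Y_P/(r^2\Delta).
\]
Translation by $\mathbf jr^2w$ shifts $\xi$ by exactly $\mathbf j$ strips. So by (D2), the cost of the chosen route depends on $\omega_{i,e}$, for $i\in P$, only if $\xi(e)$ lies in a strip of $U$.

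Let $p_u=\Pp(u\in U\mid\cO)$ and $\nu=\sum_up_u=\E[\,|U|\mid\cO]$. Given $\cO$, the set $U'$ is independent of $\mathbf j$. Hence
\begin{equation}\label{eq:spread}
p_u=\frac1r\sum_{j=1}^r\Pp(u+j\in U'\mid\cO)\le\min\{1,\nu/r\}.
\end{equation}

Fix a $k$-block $I\subset P$. Let $F'^{u}$ be $F'$ after resampling the $\omega_{i,e}$ with $i\in I$ and $\xi(e)$ in strip $u$. If $u\notin U$, then $F'^u\le F'$. Conditionally on everything except the rows of $I$, the variables $F'$ and $F'^u$ have the same law, and the bounded differences inequality applies to them. So w.h.p.\ $|F'^u-F'|\le\Lambda^2\sqrt m$. Only polynomially many strips in $L$ can matter. We use the Efron--Stein inequality in the form $\Var Y\le\sum_u\E(Y^u-Y)_+^2$ \cite[Theorem~3.1]{BLM}, for $Y=\E[F'\mid\cO,\omega_I]$ and conditionally on $\cO$. It gives
\[
\E f_I'^2\le2\Lambda^4m\sum_u\E\bigl[\Pp(u\in U\mid\cO,\omega_I)^2\bigr]+\varepsilon_L .
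\]
Given $\cO$, the $r$ variables $\Pp(u\in U\mid\cO,\omega_I)-p_u$, for $I\subset P$, are the projections of $\mathbf 1_{\{u\in U\}}$ onto orthogonal subspaces of $L^2$. By Bessel's inequality,
\[
\sum_{I\subset P}\E\bigl[\Pp(u\in U\mid\cO,\omega_I)^2\bigm|\cO\bigr]\le p_u+rp_u^2 .
\]
By \eqref{eq:spread}, the right side sums over $u$ to at most $\nu+\nu\min\{r,\nu\}$. Write $\nu'=\E[Y_P\mid\cO]/(r^2\Delta)$, so that $\nu\le2+\nu'$. The last bound is at most $12$ if $\nu'\le1$, and at most $6r\nu'$ otherwise. Therefore
\begin{equation}\label{eq:group}
\sum_{I\subset P}\E f_I'^2\le C\Lambda^4m\Bigl(1+\frac{\E Y_P}{r\Delta}\Bigr).
\end{equation}

\noindent\emph{Step 5: summation.}
The law of the new sequence of rows is the same for every $Q$, and the rows of $P$ occupy the places $P+r^3m$ in it. So all the expectations $\E Y_P$ can be computed from a single optimal route to $(t,b')+V_m$, in which they refer to disjoint sets of rows.

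Let $c_I$ be the cost of this route in a block $I$ of at most $m$ rows. W.h.p.\ every stretch within $I$ costs at least $-\Lambda\sqrt m$. Then every initial stretch of $I$ costs at most $c_I+\Lambda\sqrt m$, and every single step costs at most $c_I+2\Lambda\sqrt m$. By (D3), the $\xi$-coordinate stays within $2\Delta(c_I/\sqrt m+2\Lambda)$ of its value at the start of $I$. By (D1) and $\sqrt m\le2\Delta$, the marked intervals have radius at most $2\Lambda\Delta(c_I/\sqrt m+4\Lambda)$. Hence $Y_P$ is at most $8\Lambda\Delta$ times the sum of the nonnegative numbers $c_I/\sqrt m+4\Lambda$ over the corresponding blocks. There are at most $4L/m$ blocks in all, and by \eqref{eq:close} the $c_I$ have expected sum at most $2\Lambda\sqrt L$. Thus
\[
\sum_P\E Y_P\le C\Lambda^2\Delta L/m .
\]
There are at most $2L/(Mm)$ full blocks $Q$ and at most $2L/(rm)$ groups $P$. Summing \eqref{eq:replace} and \eqref{eq:group} gives $E_k\le C\Lambda^6L/r$, which proves \eqref{eq:var}.
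\end{proof}

\subsection{Comparison with a directed model}\label{sec:comparison}
We return to the lattice and set up a proof of Theorem~\ref{thm:bounded} by contradiction. Let $\alpha\in[0.4999,1/2)$, to be chosen later; the constants $C,c$ will not depend on it. For $\kappa>0$ put
\[
\phi(y)=(1+y)^\alpha+\kappa(1+y)^{3/4},\qquad A=\sup_{x\in\Z^d}\frac{\|T(0,x)-\mu(x)\|_\psi}{\phi(\mu(x))}.
\]
By \eqref{eq:apriori}, $A<\infty$. It suffices to find $C_1=C_1(d)$ such that $A\le C_1K^{C_1}$ for every $\kappa$, since we can then let $\kappa\to0$.

Suppose that $A>C_1K^{C_1}$. Choose $x_*$ at which the ratio is at least $A/2$, and put
\[
N=\mu(x_*),\qquad S=\|T(0,x_*)-N\|_\psi .
\]
Then $AN^\alpha/2\le S$ and $A\le2S\le CK^2N$. By taking $C_1$ large, \emph{we may assume that $N$ exceeds any fixed constant times any fixed power of $K$}. We do so without further comment.

Define $\sigma(y)=C_2S\max\{(y/N)^\alpha,(y/N)^{3/4}\}$. If $C_2=C_2(d)$ is large, the choice of $x_*$ gives
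\begin{equation}\label{eq:H}
\|T(u,v)-\mu(v-u)\|_\psi\le\sigma(y)\quad\text{for all }u,v\in\R^d\text{ and }y\ge\max\{K,\mu(v-u)\}.
\end{equation}
Here the rounding error $dK$ is absorbed because $\sigma(K)\ge C_2A/2$. We have $\sigma(my)=m^\alpha\sigma(y)$ if $y,my\le N$, and $\sigma(my)\le m^{3/4}\sigma(y)$ for all $m\ge1$. By \eqref{eq:apriori}, $\sigma(N)\le N^{0.8}$.

By \eqref{eq:apriori} and a union bound, for each $u$, outside an event of probability $e^{-N^{0.1}}$,
\begin{equation}\label{eq:crude}
|T(y,y')-\mu(y'-y)|\le N^{0.9}\quad\text{for all }y,y'\in u+N^{1.01}B_0 .
\end{equation}
Suppose that \eqref{eq:crude} holds and $\mu(v-u)\le N^{1.005}$. Then geodesics from $u$ to $v$ stay in this ball. By additivity, any two points $y,y'$ that occur in this order on such a geodesic satisfy
\begin{equation}\label{eq:crude2}
g(y'-y)\le g(v-u)+4N^{0.9},\qquad\mu(y'-y)\le\mu(v-u)+4N^{0.9}.
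\end{equation}

\paragraph{Coordinates.}
Fix a supporting $\ell$, a scale $n\in[N^{0.999},N]$, and a parameter $\Gamma\le N^{0.001}$ that exceeds a large constant depending on $d$. Put
\[
s=\sigma(n)\in[N^{0.49},N^{0.8}],\qquad\eta=\Gamma^{-9},\qquad\Sigma=\{z:\ell(z)=n,\ g(z)\le s\}.
\]
The set $\Sigma$ is a convex body in its hyperplane, and it contains $k_0=nu_0$. As in Auerbach's lemma, choose $k_1,\dots,k_{d-1}\in\Sigma$ to maximize $|\det(k_0,\dots,k_{d-1})|$. For $z=\sum_jz_jk_j$ write $\|z\|=\max_j|z_j|$, and write $0\preceq z$ if all $z_j\ge0$. Note that $\ell(z)=n\sum_jz_j$. Let $\mathbf k=\sum_jk_j$. Then
\begin{gather}
g(z)\le d\rho s\ \text{ and }\ \mu(z)\le2d\rho n\qquad\text{if }0\preceq z\preceq\rho\mathbf k,\label{eq:cheap}\\
\|z\|\le d\max\{g(z)/s,\ \ell(z)/n\}\qquad\text{for all }z.\label{eq:gauge}
\end{gather}
The first line is subadditivity. For the second, by homogeneity assume $g(z)\le s$ and $\ell(z)\le n$. Adding a nonnegative multiple of $k_0$ moves $z$ into $\Sigma$, so maximality of the determinant gives $|z_j|\le1$ for $j\ge1$. Also $-s/2\le\ell(z)\le n$, so $|z_0|\le d$.

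By \eqref{eq:gauge}, $\|z\|\le2d\mu(z)/s$. In particular, lattice edges and rounding errors have norm $\|\cdot\|$ at most $N^{-0.48}$.

\begin{lemma}\label{lem:chain}
For $v\in\R^d$ and $\eta\le\rho\le1$, let $W_\rho(v)$ be the supremum of $\tau(v,v+z)$ and $\tau(v-z,v)$ over $0\preceq z\preceq\rho\mathbf k$. Then $\|W_\rho(v)\|_\psi\le Cs\rho^{1/3}$.
\end{lemma}
\begin{proof}
Expanding the coordinates in binary, write $z=\sum_{j\ge1}\rho2^{-j}\epsilon_j$, where each $\epsilon_j$ has coordinates in $\{0,1\}$. Travel from $v$ to $v+z$ through the partial sums. As $z$ varies, the $j$th step has at most $2^{dj}$ possibilities. While $\rho2^{-j}n\ge K$, \eqref{eq:H} and \eqref{eq:cheap} show that the largest of their reduced times has $\psi$-norm at most $Cjs(\rho2^{-j})^{1/3}$. The rest of the journey has $\mu$-length at most $CK$, so it costs at most $CK^3\le s\rho^{1/3}$. Sum over $j$. The times $\tau(v-z,v)$ are treated in the same way.
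\end{proof}

\begin{lemma}\label{lem:confine}
Let $1\le m\le2\Gamma$, $\lambda\ge1$ and $\mu(z)\le mn$. Put $\rho=C(g(z)/s+m\lambda)$, with $C$ large. Outside an event of probability $C\rho^de^{-\lambda}+e^{-N^{0.1}}$, every geodesic from $0$ to $z$ stays in $\{y:\|y\|\le\rho\}$.
\end{lemma}
\begin{proof}
Assume \eqref{eq:crude} with $u=0$. Let $y$ be the first vertex of a geodesic with $\|y\|>\rho$. Choose $y^-$ with integer coordinates in the basis $(k_j)$ such that $y^-\preceq y\preceq y^+:=y^-+\mathbf k$. Then
\[
\tau(0,z)=\tau(0,y)+\tau(y,z)\ge\tau(0,y^+)+\tau(y^-,z)-W_1(y^+)-W_1(y^-).
\]
There are at most $C\rho^d$ candidates for $y^-$. By \eqref{eq:crude2} we need only consider those with $\mu(y^+),\mu(z-y^-)\le C'mn$, where $C'$ denotes constants independent of the one in $\rho$. Apply \eqref{eq:H} and Lemma~\ref{lem:chain} to each candidate. Outside probability $C\rho^de^{-\lambda}$, the display then gives $g(y^+)\le g(z)+C'm\lambda s$. By \eqref{eq:gauge}, $\|y^+\|\le d(g(z)/s+C'm\lambda)<\rho-1$, a contradiction.
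\end{proof}

\paragraph{The directed model.}
Let $\LL\subset\Z^d$ be the group generated by $\lfloor\eta(k_j-k_0)\rfloor$ for $1\le j<d$. Put $q=\lfloor k_0\rfloor$ and $p=\lfloor2d\eta\mathbf k\rfloor$. The bound on rounding errors gives three facts.
\begin{itemize}
\item All coordinates of $p$ in the basis $(k_j)$ lie in $[d\eta,3d\eta]$.
\item If $a\in\LL$ and $\|a\|\le\Gamma^6$, then its coefficients in the generators are at most $2\Gamma^{15}$ in absolute value. So there are at most $\Gamma^{16d}$ such points, and each has $|\ell(a)|\le N^{0.02}$.
\item If $0\le i\le\Gamma$ is an integer, $|\ell(y)-in|\le K$ and $\|y\|\le\Gamma^3$, then there is $a\in\LL$ with $\|y-iq-a\|\le d\eta$. To find it, round $y_1,\dots,y_{d-1}$ to multiples of $\eta$.
\end{itemize}
For $a\in\LL$ put $z_a=q+a+2p$, and let
\[
\cA=\{a\in\LL:\|a\|\le\Gamma^4,\ g(z_a)\le\Gamma^4s\}.
\]
For $a\in\cA$ we have $n\le\ell(z_a)\le\mu(z_a)\le1.2n$. Let $\tau_1,\tau_2,\dots$ be reduced times in independent copies $\omega_1,\omega_2,\dots$ of the weights. Define
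\[
X_i(a,b)=s^{-1}\tau_i(a-p,\ q+b+p)\quad\text{if }b-a\in\cA,
\]
and $X_i(a,b)=\infty$ otherwise. Define $G_t(b)$ from these rows as in Section~\ref{sec:directed}.

The padding by $p$ is there because $g$ may change steeply when an endpoint is moved sideways. With the padding, endpoints are only ever moved in the cheap directions of \eqref{eq:cheap}.

\begin{lemma}\label{lem:compare}
Let $1\le t\le\Gamma$ be an integer.
\begin{itemize}
\item[(a)] Suppose $\ell(x)=tn$, $g(x)\le\Gamma^2s$, $b\in\LL$ and $\|x-tq-b\|\le d\eta$. Then for $y\le\Gamma^3$,
\[
\Pp(\tau(0,x)\le ys)\le\Pp(G_t(b)\le y+1)+e^{-\Gamma}.
\]
\item[(b)] Suppose $G_t(b)$ is finite, and let $z=t(q+5p)+b$. There is a coupling in which $\tau(0,z)\le s(G_t(b)+1)$ with probability at least $1-e^{-\Gamma}$. Moreover $tn\le\ell(z)\le1.1tn$, $\mu(z)\le2tn$ and $g(z)\le2\Gamma^5s$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:chain}, for each $v$,
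\begin{equation}\label{eq:connect}
\Pp\bigl(W_{9d\eta}(v)>s/(2\Gamma)\bigr)\le2e^{-c\Gamma^2}.
\end{equation}
We will discard at most $\Gamma^C$ events, each of probability at most $Ce^{-c\Gamma^{3/2}}$. Their total probability is less than $e^{-\Gamma}$.

(a) Take a geodesic from $0$ to $x$. Let $y_0=0$ and $y_t=x$, and for $0<i<t$ let $y_i$ be its first vertex with $\ell(y_i)\ge in$. By \eqref{eq:crude2}, and by Lemma~\ref{lem:confine} with $m=2t$ and $\lambda=\Gamma^{3/2}$, we may assume that
\[
|\ell(y_i)-in|\le K,\qquad\|y_i\|\le\Gamma^3,\qquad\mu(y_i-y_{i-1})\le1.1n .
\]
Apply Lemma~\ref{lem:BK} to the tuples of paths whose endpoints satisfy these conditions, taking the $i$th copy of the weights to be $\omega_i$ translated by $(i-1)q$. It remains to consider the event that some such sequence has
\[
\sum_{i=1}^t\tau_i\bigl(y_{i-1}-(i-1)q,\ y_i-(i-1)q\bigr)\le ys .
\]
Choose $a_i\in\LL$ with $\|y_i-iq-a_i\|\le d\eta$, $a_0=0$ and $a_t=b$. The vectors from $a_{i-1}-p$ to $y_{i-1}-(i-1)q$, and from $y_i-(i-1)q$ to $q+a_i+p$, lie between $0$ and $4d\eta\mathbf k$. So by \eqref{eq:connect}, applied at all possible such points, we may assume that
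\[
\sum_{i=1}^t\tau_i(a_{i-1}-p,\ q+a_i+p)\le(y+1)s .
\]
The $i$th displacement here is $z_{a_i-a_{i-1}}$, and it has $\mu$-length at most $2n$. By \eqref{eq:H} we may assume that each term is at least $g(z_{a_i-a_{i-1}})-\Gamma^2s$. Since $g\ge0$, this forces $g(z_{a_i-a_{i-1}})\le\Gamma^4s$ for each $i$. Thus $(a_i)$ is a route, and $G_t(b)\le y+1$.

(b) We have $\ell(p)\ge N^{0.98}$. By \eqref{eq:crude2} and $\ell\ge-g/2$, we may assume that for $i\le t$, $\|a\|\le\Gamma^5$ and $a'-a\in\cA$, the geodesics defining $X_i(a,a')$ lie in the slab $\{-2\ell(p)\le\ell\le n+2\ell(p)\}$. Let $v=q+5p$. The translates of this slab by $0,v,\dots,(t-1)v$ are disjoint. Fill the $i$th translate with the translated weights of $\omega_i$, and use fresh weights elsewhere. The result is an i.i.d.\ configuration.

In this configuration the translated geodesics of an optimal route can be joined. The $i$th one ends at $iv+a_i-4p$, and the next starts at $iv+a_i-p$. By \eqref{eq:connect} we may assume that each gap $3p$ is crossed at cost at most $s/\Gamma$. Hence $\tau(-p,z-p)\le s(G_t(b)+1)$, and we translate by $p$. The bounds on $z$ hold because it is a sum of $t$ vectors $z_a+3p$ with $a\in\cA$.
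\end{proof}

\subsection{Application of Theorem~\ref{thm:directed}}
For a supporting $\ell$ and $N^{0.999}\le n\le N$, define
\[
e_\ell(n)=\min\{\E\tau(0,z):z\in\Z^d,\ n\le\ell(z)\le5n\}.
\]
Since $h\ge\mu\ge\ell$, we have $e_\ell(n)\ge0$. Taking $z=\lfloor2nu_0\rfloor$ in \eqref{eq:H} shows $e_\ell(n)\le C\sigma(n)$.

\begin{proposition}\label{prop:gain}
Let $\delta\in(0,1)$. Let $L$ be as in Section~\ref{sec:directed}, with $J$ large enough in terms of $\delta$ and $d$, and suppose that $L^{1/2-\alpha}\le2$. If $N/L\le n'\le N/4$, $\ell$ is supporting and $n'\le\ell(x)\le\mu(x)\le2n'$, then
\[
\Pp\bigl(\tau(0,x)\le e_\ell(n')-\delta\sigma(n')\bigr)\le\delta .
\]
\end{proposition}
\begin{proof}
Use the directed model of Section~\ref{sec:comparison} with $n=\ell(x)/L$ and $\Gamma=2L$. Since $2Ln\le N$,
\begin{equation}\label{eq:scales}
\sigma(2mn)\le s\sqrt{2m}\quad\text{for }1\le m\le L,\qquad\sigma(n')\le s\sqrt L\le4\sigma(n').
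\end{equation}
If $g(x)>\frac12\Lambda s\sqrt L$, the claim follows directly from \eqref{eq:H}. So assume $g(x)\le\frac12\Lambda s\sqrt L$.

Let $\xi(z)=z_1$, the coordinate along $k_1$, and give each edge the position of its midpoint. Let $\theta(a)=g(z_a)/s$. For $b-a\in\cA$, define $\tilde X_i(a,b)$ by changing $X_i(a,b)$ in two ways. First, allow only paths whose edges satisfy $|\xi(e)-\xi(a)|\le\Lambda(1+\theta(b-a))$. Then project the result onto the interval of radius $\Lambda$ about $\theta(b-a)$. These rows are i.i.d.\ and stationary, and satisfy (D0)--(D2) with $C_0=17d$. Write $\tilde G$ for their least costs.

Put $\lambda=(\log L)^{5/2}$. By \eqref{eq:H} and Lemma~\ref{lem:confine} with $m=2$, outside probability $L^Ce^{-\lambda}$ we have $\tilde X_i(a,b)=X_i(a,b)$ for all $i\le3L$, all reachable $a$ and all $b$.

We check (D3). Given $m$, let
\[
\Delta^*=\max\{|\xi(z)|:g(z)\le s\sqrt m,\ \ell(z)\le mn\}.
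\]
The point $\sqrt m\,k_1$ shows that $\Delta^*\ge\sqrt m$. Adding a multiple of $k_0$, we may take a maximizer $z^*$ with $\ell(z^*)=mn$. Choose $w_m\in\LL$ with $\|z^*-mq-w_m\|\le d\eta$. Then $\Delta_m\ge\Delta^*/2\ge\sqrt m/2$.

Apply Lemma~\ref{lem:compare}(a) to $z^*$ and to $mk_0$, and use \eqref{eq:H} and \eqref{eq:scales}. This shows that $G_m(w_m)$ and $G_m(0)$ are at most $C\lambda\sqrt m$, outside probability $Ce^{-\lambda}$.

Next let $j\le m$, suppose $G_j(b)$ is finite, and put $z=j(q+5p)+b$. By Lemma~\ref{lem:compare}(b) and \eqref{eq:H}, outside probability $Ce^{-\lambda}$ we have $g(z)/s\le G_j(b)+C\lambda\sqrt m$. By homogeneity,
\[
|\xi(z)|\le\Delta^*\max\Bigl\{\frac{g(z)}{s\sqrt m},\ \frac{\ell(z)}{mn}\Bigr\}\le\Delta^*\Bigl(\frac{g(z)}{s\sqrt m}+2\Bigr).
\]
Since $|\xi(z)-\xi(b)|\le1$, we get $|\xi(b)|\le\Delta^*(G_j(b)/\sqrt m+C\lambda)$. A union bound over $j$ and $b$ gives (D3) for the rows $\tilde X_i$.

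Now choose $b\in\LL$ with $\|x-Lq-b\|\le d\eta$. By Lemma~\ref{lem:compare}(a) and \eqref{eq:H}, $\tilde G_L(b)\le\frac34\Lambda\sqrt L+1$ outside probability $\varepsilon_L$. Hence $\E\tilde G_L(b)\le\Lambda\sqrt L$. Theorem~\ref{thm:directed}, with $\delta'=\delta/8$ in place of $\delta$, supplies a pair $(t,b')$.

The point $z=t(q+5p)+b'$ has $n'\le\ell(z)\le5n'$. By \eqref{eq:H} and the bounds in Lemma~\ref{lem:compare}(b), $\E(\tau(0,z)/s)^2\le L^C$. The coupling in that lemma therefore gives
\[
\E\tilde G_t(b')\ge\E\tau(0,z)/s-2\ge e_\ell(n')/s-2 .
\]
Finally, apply Lemma~\ref{lem:compare}(a) with $y=e_\ell(n')/s-2\delta'\sqrt L$. For large $J$,
\[
\Pp\bigl(\tau(0,x)\le e_\ell(n')-2\delta's\sqrt L\bigr)\le\Pp\bigl(\tilde G_L(b)\le\E\tilde G_t(b')-\delta'\sqrt L\bigr)+\varepsilon_L\le2\delta' .
\]
By \eqref{eq:scales}, $2\delta's\sqrt L\le\delta\sigma(n')$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bounded}}\label{sec:proof}
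We choose the parameters in the following order; each depends only on $d$. Take a large integer $H$ and put $R=H^{20}$. Take $\delta\le H^{-4}$ small in terms of $R$. Take $L\ge R$ as in Proposition~\ref{prop:gain}. Take $\alpha\in[0.4999,1/2)$ with $L^{1/2-\alpha}\le2$, and finally take $C_1$ large. The constants $C,c$ below do not depend on these choices. We will show that $S\le CH^{-\alpha}S$, a contradiction.

\medskip\noindent\emph{The lower tail.}
Let $N/R\le n\le N/4$, and let $\ell$ be supporting with $\ell(x)=\mu(x)=Rn$. We claim that
\begin{equation}\label{eq:lower}
\Pp\bigl(\tau(0,x)\le Re_\ell(n)-C\lambda\sigma(n)\bigr)\le2e^{-\lambda}\quad\text{for }1\le\lambda\le N^{0.001}.
\end{equation}
Use the directed model at scale $n$ with $\Gamma=\max\{R,\lambda\}$. For $a'-a\in\cA$ let $Y=(e_\ell(n)/s-X_i(a,a'))_+$. By \eqref{eq:H}, $\|Y\|_\psi\le C$. By Proposition~\ref{prop:gain}, applied to $z_{a'-a}$ with $n'=n$, we have $\Pp(Y>\delta)\le\delta$. The Cauchy--Schwarz inequality gives $\E e^{cY}\le1+C\sqrt\delta$ for a suitable $c$.

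Let $Y_i$ be the maximum of these variables over the at most $\Gamma^{32d}$ steps in row $i$ that a route from $0$ can use. The $Y_i$ are independent, so
\[
\E\exp\Bigl(c\sum_{i=1}^RY_i\Bigr)\le\bigl(1+C\sqrt\delta\,\Gamma^{32d}\bigr)^R\le e^\lambda .
\]
Indeed, if $\Gamma\le R^2$, the middle term is at most $2$ by the choice of $\delta$. If $\Gamma>R^2$, then $\Gamma=\lambda$, and the middle term is at most $(C\lambda)^{32d\sqrt\lambda}\le e^\lambda$ because $R$ is large. For every $b$ we have $G_R(b)\ge Re_\ell(n)/s-\sum_iY_i$. So Markov's inequality and Lemma~\ref{lem:compare}(a) prove \eqref{eq:lower}.

Take $n=N/R$ and $\ell$ with $\ell(x_*)=N$. Since $e_\ell\ge0$ and $R\ge H$,
\begin{equation}\label{eq:lowerstar}
\Pp\bigl(T(0,x_*)-N\le-C\lambda\sigma(N/H)\bigr)\le2e^{-\lambda}\quad\text{for }1\le\lambda\le N^{0.001}.
\end{equation}

\noindent\emph{The mean.}
Put $n=N/H^6$ and $n'=N/H$. For any supporting $\ell$, apply \eqref{eq:lower} to $x=Rnu_0$ with $\lambda=2$. By \eqref{eq:H}, $\tau(0,x)\le2\sigma(Rn)$ with probability at least $1-2e^{-2}$. Since $4e^{-2}<1$, it follows that
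\[
e_\ell(n)\le C\sigma(Rn)/R\le CR^{-1/4}\sigma(n)=CH^{-5}\sigma(n).
\]
The minimizer $z$ in the definition of $e_\ell(n)$ has $n\le\ell(z)\le\mu(z)\le h(z)\le6n$. So Lemma~\ref{lem:hull} applies with radius $6n$ and $\epsilon=CH^{-5}\sigma(n)/n$. For $x\in\Z^d$ with $\mu(x)\le2n'=2H^5n$, it gives
\begin{equation}\label{eq:mean}
h(x)-\mu(x)\le C\sigma(n)=CH^{-5\alpha}\sigma(n')\le CH^{-2}\sigma(n').
\end{equation}

\noindent\emph{The upper tail.}
For $0\le i\le H$ let $x_i=\lfloor ix_*/H\rfloor$, and for $i\ge1$ put
\[
\Theta_i=\frac{T(x_{i-1},x_i)-\mu(x_i-x_{i-1})}{\sigma(2n')}.
\]
Then $\|\Theta_i\|_\psi\le1$. Apply Proposition~\ref{prop:gain} at the scale $\mu(x_i-x_{i-1})$, with a supporting functional that agrees with $\mu$ at $x_i-x_{i-1}$. It gives $\Pp(\Theta_i\le-\delta)\le\delta$, so $\E(\Theta_i)_-\le C\sqrt\delta\le CH^{-2}$. With \eqref{eq:mean} we get $\E(\Theta_i)_+\le CH^{-2}$. By Cauchy--Schwarz,
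\[
\E e^{(\Theta_i)_+/4}\le1+\E\bigl[(\Theta_i)_+e^{(\Theta_i)_+/4}\bigr]\le1+C/H .
\]
Let $\mathcal L_i$ be the event that some path from $x_{i-1}$ to $x_i$ inside $x_{i-1}+2n'B_0$ is faster than every path from $x_{i-1}$ to the complement of this ball. By \eqref{eq:crude}, $\Pp(\mathcal L_i^c)\le e^{-N^{0.1}}$. The variable $(\Theta_i)_+\mathbf 1_{\mathcal L_i}$ depends only on edges touching the ball. So these variables are independent within each residue class of $i$ modulo $5$. H\"older's inequality gives
\[
\E\exp\Bigl(\frac1{20}\sum_{i=1}^H(\Theta_i)_+\mathbf 1_{\mathcal L_i}\Bigr)\le(1+C/H)^{H/5}\le C .
\]
By the triangle inequality, $T(0,x_*)-N\le\sigma(2n')\sum_i(\Theta_i)_++CHK$. Combining this with \eqref{eq:lowerstar},
\begin{equation}\label{eq:final}
\Pp\bigl(|T(0,x_*)-N|>C\lambda\sigma(N/H)\bigr)\le Ce^{-\lambda}\quad\text{for }1\le\lambda\le N^{0.001}.
\end{equation}
For $\lambda>N^{0.001}$, \eqref{eq:final} follows from \eqref{eq:gauss}. Indeed, $|h(x_*)-N|\le S\le\lambda\sigma(N/H)$, and $\lambda\sigma(N/H)^2/(K^5N)\ge N^{0.0008}/(HK^5)$, which is large.

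Thus \eqref{eq:final} holds for all $\lambda\ge1$, and $S\le C\sigma(N/H)\le C'H^{-\alpha}S$ with $C'=C'(d)$. Since $0<S<\infty$, this is impossible for large $H$. \qed

\section{Proofs of Theorems~\ref{thm:fluct} and~\ref{thm:shape}}\label{sec:shape}

We now assume only (A). Constants in this section may depend on the law of $t_e$.

Call two vertices $*$-adjacent if their $\ell^\infty$-distance is one. For a finite $*$-connected set $V$, let $\partial V$ consist of the vertices that are $*$-adjacent to $V$ and lie in the infinite component of $\Z^d\setminus V$. Then $\partial V$ is connected in $\Z^d$ \cite[Lemma~2.23]{Kes86}.

Call a vertex \emph{bad} if it touches an edge of weight greater than $K_*$. Vertices of the same parity are bad independently. Counting paths therefore shows that, for $K_*$ large, the $*$-cluster of bad vertices at a given site has $\ell^\infty$-diameter at least $k$ with probability at most $e^{-k}$. Put $K_k=2K_*(9k)^d$, and let $T_k$ and $\mu_k$ refer to the weights $t_e\wedge K_k$. Increasing $K_*$, we may assume that these weights satisfy \eqref{eq:K} with $K=K_k$.

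\begin{lemma}\label{lem:shell}
Let $\|x\|_\infty\ge20k$ and put $D_k(v)=T(v,v+5ke_1)$. Outside an event of probability $C(K_k^2\|x\|_1)^de^{-k}$,
\[
T_k(0,x)\le T(0,x)\le T_k(0,x)+2K_k+D_k(0)+D_k(x).
\]
The same holds with $T$ replaced by $T_{k+1}$ throughout.
\end{lemma}
\begin{proof}
As in Lemma~\ref{lem:apriori}, we may assume that a $T_k$-geodesic $\pi$ from $0$ to $x$ has at most $2K_k^2\|x\|_1$ edges. We may also assume that all bad clusters within distance $3K_k^2\|x\|_1$ of $0$ have diameter less than $k$.

Suppose an edge of $\pi$ has $t_e>K_k$ and has an endpoint outside both boxes $v+[-k,k]^d$, $v\in\{0,x\}$. Let $V$ be the bad cluster of its endpoints. Both $0$ and $x$ lie in the infinite component of $\Z^d\setminus V$, so $\pi$ meets $\partial V$ before and after this edge. The set $\partial V$ is connected and has no bad vertex. Hence that portion of $\pi$ can be replaced by a path of time at most $K_*|\partial V|<K_k$, a contradiction.

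For $v\in\{0,x\}$, let $V_v$ be the union of the box about $v$ and all bad clusters that meet it or are $*$-adjacent to it. Then $\partial V_v$ has no bad vertex, has at most $(9k)^d$ vertices, and separates $v$ from $v+5ke_1$. Between its last visit to $V_0$ and its next visit to $V_x$, the path $\pi$ joins $\partial V_0$ to $\partial V_x$ using no edge of weight above $K_k$. Each $v$ can be joined to any point of $\partial V_v$ in time $D_k(v)+K_k$. This proves the upper bound, and the lower bound is trivial. The same argument applies to $T_{k+1}$.
\end{proof}

We also use the following result \cite[Theorem~4]{Ahl}.

\begin{lemma}[Ahlberg]\label{lem:ahl}
Suppose $\E Z^p<\infty$ for some $p>0$. For each $q\ge1$ there is $C$ such that, for all $z\in\Z^d$ and $y\ge\|z\|_1$,
\[
\Pp(T(0,z)-\mu(z)>y)\le C\,\Pp(Z>y/C)+Cy^{-q}.
\]
\end{lemma}

\begin{proof}[\bf Proof of Theorem~\ref{thm:fluct}]
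Let $\|u\|_1=1$ and $x=\lfloor e^{k/(2d)}u\rfloor$, with $k$ large. Apply Lemma~\ref{lem:shell} to $T_{k+1}$, for which $D_k\le5kK_{k+1}$, and apply Theorem~\ref{thm:bounded} to $T_k$ and $T_{k+1}$. The resulting bounds hold together with positive probability, so $\mu_{k+1}(x)-\mu_k(x)\le Ck^C\|x\|_1^{1/2}$. Hence
\[
0\le\mu_{k+1}(u)-\mu_k(u)\le Ck^Ce^{-k/(4d)}.
\]
So $\mu_k$ increases to a norm $\mu_\infty$, and $\mu_\infty-\mu_k\le Ce^{-ck}\|\cdot\|_1$.

Put $\chi=(\alpha+1/2)/2$. For large $x\in\Z^d$ take $k=\lceil\|x\|_1^\epsilon\rceil$. Here $\epsilon>0$ is so small that Theorem~\ref{thm:bounded} gives $\|T_k(0,x)-\mu_k(x)\|_\psi\le\|x\|_1^{\chi-2\epsilon}$, and $K_k=o(\|x\|_1^\chi)$. By Lemma~\ref{lem:shell}, outside probability $C\exp(-c\|x\|_1^\epsilon)$,
\begin{equation}\label{eq:general}
-\|x\|_1^\chi\le T(0,x)-\mu_\infty(x)\le\tfrac12\|x\|_1^\chi+D_k(0)+D_k(x).
\end{equation}
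The variables $D_k(0)/k$ converge in probability, so they are tight. This proves (a) with $\mu_\infty$ in place of $\mu$, and consequently $\mu_\infty=\mu$.

Now suppose $\E Z^p<\infty$, and let $q\ge1$. For large $x$ and all $y\ge\|x\|_1^\chi$,
\begin{equation}\label{eq:uppertail}
\Pp(T(0,x)-\mu(x)>y)\le C\,\Pp(Z>y/C)+Cy^{-q}.
\end{equation}
For $y\ge\|x\|_1$ this is Lemma~\ref{lem:ahl}. For smaller $y$ it follows from \eqref{eq:general} and Lemma~\ref{lem:ahl} applied to $z=5ke_1$. Integrating \eqref{eq:uppertail} with $q>p$ bounds the $p$th moment of the positive part of $T(0,x)-\mu(x)$ by $C\|x\|_1^{p\chi}$. The negative part is at most $\mu(x)$, so \eqref{eq:general} bounds its moment as well. The finitely many remaining $x$ are covered by Lemma~\ref{lem:ahl}. This proves (b).
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:shape}]
By \eqref{eq:general} and the Borel--Cantelli lemma, almost surely
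\begin{equation}\label{eq:as}
T(0,x)\ge\mu(x)-\|x\|_1^\chi\quad\text{for all but finitely many }x .
\end{equation}
So for large $t$, every $x$ with $T(0,x)\le t$ has $\|x\|_1\le Ct$ and then $\mu(x)\le t+Ct^\chi$. This gives \eqref{eq:outer}.

The condition $\E Z^{d/\gamma}<\infty$ is equivalent to $\sum_x\Pp(Z>a\|x\|_1^\gamma)<\infty$, for any fixed $a>0$. Suppose it holds. By \eqref{eq:uppertail} with $q=2d/\gamma$, almost surely $T(0,x)\le\mu(x)+\|x\|_1^\gamma$ for all but finitely many $x$. Thus, for large $t$ and a suitable $C$, the lattice point nearest to any point of $(t-Ct^\gamma)B_0$ is reached by time $t$. This is \eqref{eq:inner}.

Suppose instead that $\E Z^{d/\gamma}=\infty$. Let $Z_x$ be the smallest weight at $x$. These variables are independent over $x$ of even parity. So almost surely, for every $a$, infinitely many $x$ have $Z_x>(a+2)\|x\|_1^\gamma$. Applying \eqref{eq:as} to the neighbors of such an $x$, we get for large $x$ that
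\[
T(0,x)>t:=\mu(x)+a\|x\|_1^\gamma .
\]
Hence $x\notin B(t)$, although $\mu(x)\le t-cat^\gamma$ with $c>0$ independent of $a$. Since $a$ is arbitrary, \eqref{eq:inner} fails for every $C$.
\end{proof}

\end{document}
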